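\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\sm{\setminus}
\def\In{\subseteq}
\def\w{\omega}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\title{Optimal path and cycle decompositions of expanders with arbitrary degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a graph on $n$ vertices with conductance at least $\gamma$ and minimum degree at least $(\gamma^{-1}\log n)^C$, where $C$ is an absolute constant. The maximum degree $\Delta$ may be arbitrary. We prove the following.
\begin{itemize}
\item[(i)] If $G$ is Eulerian, then it decomposes into exactly $\Delta/2$ cycles.
\item[(ii)] $G$ decomposes into at most $\max\{odd(G)/2,\lceil(\Delta+1)/2\rceil\}$ paths, where $odd(G)$ counts the vertices of odd degree.
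\item[(iii)] If at least $\Delta$ vertices have degree less than $\Delta$, then $G$ decomposes into $\max\{odd(G)/2,\lceil\Delta/2\rceil\}$ paths, and also into $\lceil\Delta/2\rceil$ linear forests.
\end{itemize}
The numbers in (i) and (iii) are optimal for every such graph. Glock, K\"uhn and Osthus obtained them for dense, almost regular quasirandom graphs. For graphs of linear minimum degree and constant conductance, Gir\~ao, Granet, K\"uhn and Osthus proved (i) and (ii) up to an error of $o(n)$.
\end{abstract}

\maketitle

\section{Introduction}

Haj\'os conjectured that every Eulerian graph on $n$ vertices decomposes into at most $n/2$ cycles, and Gallai conjectured that every connected graph decomposes into at most $\lceil n/2\rceil$ paths (see \cite{L}). For a given graph one can hope for much more. Write $pn(G)$ and $la(G)$ for the least numbers of paths and of linear forests into which $G$ decomposes, and $odd(G)$ for the number of vertices of odd degree. An Eulerian graph needs at least $\Delta(G)/2$ cycles, and every graph satisfies
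\[
pn(G)\ge\max\{odd(G)/2,\lceil\Delta(G)/2\rceil\},\qquad la(G)\ge\lceil\Delta(G)/2\rceil .
\]
This paper is about graphs which attain these bounds.

\subsection{Random and dense graphs}

Our starting point is the following result.

\begin{theorem}[Glock, K\"uhn, Osthus \cite{GKO}]\label{thm:GKO}
For fixed $0<p<1$, asymptotically almost surely $G\sim G_{n,p}$ decomposes into $\lfloor\Delta(G)/2\rfloor$ cycles and a matching of size $odd(G)/2$, and attains the above bounds on $pn(G)$ and $la(G)$.
\end{theorem}

They derive it from deterministic statements. These assume that $\Delta(G)-\delta(G)\le\eta n$ and that $e_G(S,T)\ge(p-\eps)|S||T|$ for all disjoint sets $S,T$ of size at least $\eps n$, where $\eps,\eta$ are small compared with the constant $p$. The main tool is the Hamilton decomposition theorem of K\"uhn and Osthus \cite{KO}.

Gir\~ao, Granet, K\"uhn and Osthus \cite{GGKO} dropped the restriction on $\Delta(G)-\delta(G)$, at the price of exactness. Suppose that $\delta(G)\ge\alpha n$, and that $e_G(S,T)\ge p|S||T|$ for every partition of $V(G)$ into sets $S,T$ of size at least $\alpha n/2$. They showed that $pn(G)\le\max\{odd(G)/2,\Delta(G)/2\}+o(n)$, and that $\Delta(G)/2+o(n)$ cycles suffice if $G$ is Eulerian.

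For sparse random graphs, Lin and Yang \cite{LY} proved the conjecture from \cite{GKO} that $pn(G)=odd(G)/2$ when $p=o(1)$ and $np/\log n\to\infty$. The linear arboricity conjecture \cite{AEH} states that $la(G)\le\lceil(\Delta(G)+1)/2\rceil$. Dragani\'c and Krivelevich \cite{DK} proved it for binomial random graphs, and a proof for all graphs of large maximum degree is given in the preprint \cite{LAC}. The preprint \cite{OAI} shows that every graph decomposes into $O(n)$ cycles and edges.

\subsection{Expanders}

We show that the exact results need neither density nor any form of regularity. Let $\vol(S):=\sum_{v\in S}d_G(v)$ and $0<\gamma\le1$. A graph or multigraph $G$ on $V$ has \emph{conductance at least $\gamma$} if
\[
e_G(S,V\sm S)\ge\gamma\min\{\vol(S),\vol(V\sm S)\}\quad\text{for all }S\In V .
\]

\begin{theorem}\label{thm:cycles}
There is a constant $C$ such that the following holds. Let $G$ be an Eulerian graph on $n\ge3$ vertices with conductance at least $\gamma$ and $\delta(G)\ge(\gamma^{-1}\log n)^C$. Then $G$ decomposes into $\Delta(G)/2$ cycles. The same holds for multigraphs with edge multiplicities at most $\mu$, where $1\le\mu\le n$, provided that $\delta(G)\ge\mu(\gamma^{-1}\log n)^C$.
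\end{theorem}

For regular graphs the cycles are Hamilton cycles. Even the Hamiltonicity of regular expanders of this kind is recent: see Brada\v{c} and Janzer \cite{BJ} and M\"uyesser \cite{M}, whose graphs are bipartite or far from bipartite. The main point of Theorem~\ref{thm:cycles} is that the degrees are arbitrary. A single graph may have degrees of every order between $(\log n)^C$ and $n$, and a typical cycle may miss almost all vertices.

\begin{theorem}\label{thm:paths}
There is a constant $C$ such that the following holds. Let $G$ be a graph on $n\ge3$ vertices with conductance at least $\gamma$ and maximum degree $\Delta$, and suppose that $m:=\delta(G)/(\gamma^{-1}\log n)^C\ge1$.
\begin{itemize}
\item[(i)] If the subgraph induced by the odd degree vertices has a perfect matching, then $G$ decomposes into $\lfloor\Delta/2\rfloor$ cycles and a matching of size $odd(G)/2$.
\item[(ii)] $pn(G)\le\max\{odd(G)/2,\lceil(\Delta+1)/2\rceil\}$ and $la(G)\le\lceil(\Delta+1)/2\rceil$.
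\item[(iii)] $pn(G)=\max\{odd(G)/2,\lceil\Delta/2\rceil\}$ and $la(G)=\lceil\Delta/2\rceil$, provided that $\Delta$ is odd or
\begin{equation}\label{eq:def}
\sum_{v\in V(G)}\min\{\Delta-d_G(v),m\}\ge\Delta .
\end{equation}
\end{itemize}
\end{theorem}

In particular, the conjectures of Haj\'os and Gallai hold for these graphs. Condition \eqref{eq:def} is satisfied if at least $\Delta$ vertices have degree less than $\Delta$, for instance if the vertex of maximum degree is unique. If $\Delta-\delta(G)\le m$, then \eqref{eq:def} says that $e(G)\le(n-1)\Delta/2$. This is necessary for a decomposition into $\Delta/2$ linear forests, so in that case both parameters are always determined.

The dense graphs from \cite{GKO} and \cite{GGKO} described above have conductance bounded below by a constant. So our theorems contain the quasirandom cycle, path and linear forest theorems of \cite{GKO}, from which Theorem~\ref{thm:GKO} follows. They also replace the errors $o(n)$ from \cite{GGKO} by $0$ for cycles and by at most $1$ for paths.

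The minimum degree in Theorem~\ref{thm:cycles} has to be at least a power of $1/\gamma$. Indeed, take two copies of $K_{d+1}$ with $d\ge4$ even, delete an edge from each, and restore regularity by two edges between the copies. The conductance is of order $d^{-2}$ and there is no Hamilton decomposition. Two questions are left open. We do not know whether the factor $\log n$ can be omitted. Also, if $\Delta$ is even and \eqref{eq:def} fails, then in general we determine $pn(G)$ and $la(G)$ only up to $1$.

Sections~\ref{sec:notation} and~\ref{sec:tools} contain notation and basic facts about expansion. In Section~\ref{sec:funnels} we decompose graphs into systems of paths with prescribed sets of ends. In Section~\ref{sec:routers} we build a graph which joins each such system into one cycle, with no edge left over. We prove Theorem~\ref{thm:cycles} in Section~\ref{sec:cycles} and Theorem~\ref{thm:paths} in Section~\ref{sec:paths}.

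\section{Notation}\label{sec:notation}

Multigraphs have no loops, and two parallel edges form a cycle. A multigraph is \emph{Eulerian} if all its degrees are even. Logarithms are natural. We write $f(S):=\sum_{v\in S}f(v)$, and $a=b\pm c$ means $|a-b|\le c$. For edge weights $x$, let $d_x(v)$ be the total weight at $v$.

Until the end of Section~\ref{sec:cycles}, $G$ is a fixed multigraph on $V$ as in Theorem~\ref{thm:cycles}, and `graph' means submultigraph of $G$. Put
\[
\delta:=\delta(G),\qquad k:=\Delta(G)/2,\qquad L:=\gamma^{-1}\log n,\qquad \nu:=L^{-C/4}.
\]
Since $\delta\le\mu n$, we have $n\ge(\log3)^C$. So we may assume that $n$ and $L$ are large.

Implicit constants are absolute. We write $a\ll b$ if $a\le(b/L)^c$ for a sufficiently large absolute constant $c$. The parameters $\alpha,\beta,\eps,\eta,\kappa,\lambda,\xi,\rho,\sigma$ are at most $1/L$. All of them, as well as $q,\tau,1/p,1/T$, will be at least $L^{-O(1)}$, and $C$ is chosen last. Accordingly, \emph{every statement below assumes that $\nu\ll a$ for each of its parameters $a$}.

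Let $\w(v)$ be the least number of the form $2k/2^j$ (with $j\ge 0$ an integer) which is at least $d_G(v)$. Thus $d_G(v)\le\w(v)<2d_G(v)$ and $\mu\le\nu^4\w(v)$. We call $\w(S)$ the \emph{weight} of $S$. A vertex is \emph{heavy} if $\w(v)=2k$, and \emph{light} otherwise.

A graph $J$ on a nonempty set $U$ is a \emph{$\lambda$-expander} if $d_J(v)\ge\lambda\w(v)$ for all $v\in U$ and
\[
e_J(S,U\sm S)\ge\lambda\min\{\w(S),\w(U\sm S)\}\quad\text{for all }S\In U.
\]
Each of its vertices then has weight at most $\mu|U|/\lambda\le\nu^3\w(U)$. An edge set is \emph{$\eta$-sparse} if it has at most $\eta\w(v)$ edges at each vertex $v$. A vertex set $W$ is \emph{$\eta$-sparse} if each $v\in V$ sends at most $\eta\w(v)$ edges of $G$ to $W$.

Fix a maximum cut $(X,Y)$ of $G$, and let $H$ be the bipartite graph of its edges. Switching the sides of all vertices in a set $S$ does not enlarge the cut, so $e_H(S,V\sm S)\ge e_G(S,V\sm S)/2$. Hence $H$ is a $\gamma/4$-expander. Let $\chi:=1$ on $X$ and $\chi:=-1$ on $Y$. A function $b$ on a set of vertices is \emph{balanced} if $\sum_v\chi(v)b(v)=0$.

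\section{Tools and preliminary results}\label{sec:tools}

\subsection{Concentration}

\begin{lemma}[see \cite{F} and \cite{T}]\label{lem:conc}\
\begin{itemize}
\item[(i)] Let $X_1,X_2,\dots\in[0,b]$ be finitely many random variables, revealed in turn, whose conditional expectations always sum to at most $M$. Then $\mathbb P(\sum X_i\ge M+t)\le e^{-t^2/(2b(M+t))}$. If they are independent with total mean $M$, the same bound holds for $\mathbb P(\sum X_i\le M-t)$.
\item[(ii)] Consider a sum of independent positive semidefinite matrices of dimension at most $n$ and norm at most $b$. If its mean has least eigenvalue at least $M$, then the sum has least eigenvalue at least $M/2$ with probability at least $1-ne^{-M/(8b)}$.
\end{itemize}
\end{lemma}

An event holds \emph{whp} if it fails with probability smaller than any fixed power of $1/n$. We mostly apply (i) to a degree of a vertex $v$, with $b\le\nu^3\w(v)$ and $M=O(\w(v))$. The error is then whp at most $\nu\w(v)$. We do this without further mention. A random process is always stopped as soon as one of the bounds claimed for it fails.

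\subsection{Expansion}

\begin{prop}\label{prop:basic}
Let $J$ be a $\lambda$-expander on $U$, and let $\eta\le\lambda/4$.
\begin{itemize}
\item[(i)] Deleting an $\eta$-sparse edge set and an $\eta$-sparse vertex set from $J$ leaves a $\lambda/2$-expander.
\item[(ii)] If a vertex set $W$ is $\eta$-sparse, then $\w(W)\le2\eta\w(V)$ and $\w(W\cap U)\le\eta\w(U)/\lambda$.
\item[(iii)] If $b(U)=0$ and $|b|\le\tau\lambda\w$, then $J$ carries a flow with net outflow $b(v)$ at each $v$ and at most $\tau$ on each edge. If $b$ is integral and $\tau=1$, the flow can be taken integral.
\end{itemize}
\end{prop}

Part (i) follows from the definition, (ii) by counting the edges at $W$, and (iii) from the max-flow min-cut theorem.

Next we show that expansion survives sampling. For regular graphs, matrix concentration is used in a similar way in \cite{FHMV,M}.

\begin{lemma}\label{lem:sample}
Let $J\In H$ be a $\lambda$-expander on $U$.
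\begin{itemize}
\item[(i)] If edges are kept independently, each with probability at least $q$, then whp the result is a $q\lambda^2/8$-expander.
\item[(ii)] If vertices are kept independently, each with probability at least $q$, then whp they induce a $(q\lambda)^{O(1)}$-expander.
\end{itemize}
\end{lemma}

\begin{proof}
The degree conditions follow from Lemma~\ref{lem:conc}(i). Put
\[
\mathcal E_J(f):=\sum_{uv\in E(J)}(f(u)-f(v))^2,\qquad \Var_U(f):=\min_c\sum_{u\in U}\w(u)(f(u)-c)^2 .
\]
Cheeger's inequality for reversible Markov chains (see \cite{LP}) gives $\mathcal E_J\ge(\lambda^2/2)\Var_U$. Conversely, an inequality $\mathcal E_J\ge a\Var_U$, applied to indicator functions, gives the cut condition with constant $a/2$. The form contributed by a single edge is at most $(2/\delta)\Var_U$. So (i) follows from Lemma~\ref{lem:conc}(ii), applied to functions modulo constants with the inner product given by $\Var_U$.

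For (ii), first sample only in $U\cap Y$. Let $Y'$ be the set kept, $X':=U\cap X$ and $J':=J[X'\cup Y']$. For $f$ defined on $X'$, let $Q_y(f):=\min_c\sum_{xy\in E(J)}(f(x)-c)^2$. Then $Q_y\le(\mu/\delta)\Var_{X'}$ and $\sum_{y\in U\cap Y}Q_y\ge(\lambda^2/2)\Var_{X'}$. So whp $\mathcal E_{J'}\ge\sum_{y\in Y'}Q_y\ge(q\lambda^2/4)\Var_{X'}$. Moreover, if $c$ attains $\Var_{X'}(f)$, then
\[
\lambda\sum_{y\in Y'}\w(y)(f(y)-c)^2\le\sum_{xy\in E(J')}(f(y)-c)^2\le2\mathcal E_{J'}(f)+2\Var_{X'}(f).
\]
Hence $J'$ is a $(q\lambda)^{O(1)}$-expander. Now sample in $X'$ and repeat the argument.
\end{proof}

It will be convenient to have a large subgraph in which no value of $\w$ is rare.

\begin{lemma}\label{lem:core}
There is a set $V_0\In V$ such that $H[V_0]$ is a $\gamma/16$-expander and each nonempty set $\{v\in V_0:\w(v)=a\}$ has weight at least $\w(V)/(800L)$.
\end{lemma}

\begin{proof}
Let $j(W)\le2\log n$ be the number of values of $\w$ on $W$. Among the sets $W$ with $\w(W)\ge\w(V)/2$, let $V_0$ minimise
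\[
\Phi(W):=e_H(W,V\sm W)-\frac{\gamma}{16}\w(V\sm W)+\frac{\w(V)}{800L}j(W).
\]
Then $\frac34e_H(V_0,V\sm V_0)\le\Phi(V_0)\le\Phi(V)\le\gamma\w(V)/400$, so $\w(V\sm V_0)\le\w(V)/75$. If $S\In V_0$ and $\w(S)\le\w(V)/4$, then comparison with $V_0\sm S$ gives
\[
\w(S)\ge e_H(S,V_0\sm S)\ge\frac{\gamma}{16}\w(S)+\frac{\w(V)}{800L}\big(j(V_0)-j(V_0\sm S)\big).
\]
If $\w(V)/4<\w(S)\le\w(V_0)/2$, then $e_H(S,V_0\sm S)\ge\gamma\w(S)/4-\gamma\w(V)/300\ge\gamma\w(S)/16$. Both assertions follow.
\end{proof}

\subsection{Prescribed degrees}

\begin{prop}\label{prop:konig}
Suppose that a digraph, possibly with loops, has $d^+=d^-$ at every vertex, and let $r\in\mathbb N$. Then it decomposes into $r$ digraphs with the same property, in each of which every vertex $v$ has outdegree $\lfloor d^+(v)/r\rfloor$ or $\lceil d^+(v)/r\rceil$.
\end{prop}

\begin{proof}
Split each vertex into copies with $d^+=d^-\le r$, with equality for all but at most one copy. Add loops to make the digraph $r$-regular. By K\H{o}nig's theorem it now decomposes into $1$-factors.
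\end{proof}

\begin{lemma}\label{lem:degrees}
Let $J\In H$ be a $\lambda$-expander with edge weights $x$ in $[\tau,1-\tau]$. Let $b$ be a balanced integer function on $V(J)$ with $|b-d_x|\le\lambda\tau\w/4$. Then $J$ has a spanning subgraph with degrees $b$ which is a $(\lambda\tau)^{O(1)}$-expander.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sample}(i), $J$ has a spanning $(\lambda\tau)^{O(1)}$-expander $J'$ which is $\lambda\tau/8$-sparse. Reset $x$ to $1$ on $J'$. By Proposition~\ref{prop:basic}, $J\sm J'$ carries a flow with net outflow $\chi\cdot(b-d_x)$ and at most $\tau$ on each edge. Add it to $x$, counting the direction from $X$ to $Y$ as positive. This gives weights in $[0,1]$ with degrees $b$. As $J$ is bipartite, they can be rounded to $0$ and $1$ without changing any degree or any integral weight.
\end{proof}

We also need to split a graph into many parts with prescribed degrees. It is important that the permitted relative error $\eps$ does not depend on the number $T$ of parts.

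\begin{lemma}\label{lem:split}
Let $\eps\ll\lambda$, and let $J\In H$ be a $\lambda$-expander on $U$. Let $a_1,\dots,a_T\in[\lambda/T,1/(\lambda T)]$ sum to $1$. Let $U_1,\dots,U_T$ be $\eps$-sparse vertex sets, with each vertex in at most $\eps T$ of them. Let $b_1,\dots,b_T$ be balanced integer functions on $U$ with sum $d_J$, such that $b_t=0$ on $U_t$ and $b_t=a_td_J\pm\eps\w/T$ elsewhere. Then $J$ decomposes into graphs $J_1,\dots,J_T$, where $J_t$ is a $(\lambda/T)^{O(1)}$-expander on $U\sm U_t$ with degrees $b_t$.
\end{lemma}

\begin{proof}
For each edge, independently choose two indices $s,t$ (possibly equal) among those whose sets avoid the edge, with probabilities proportional to $a_s$ and $a_t$. Put the edge into $J_{st}=J_{ts}$. By Proposition~\ref{prop:basic}(i) and Lemma~\ref{lem:sample}(i), whp each $J_{st}$ is a $\lambda^4/(32T^2)$-expander on $U\sm(U_s\cup U_t)$. Give $J_{tt}$ to part $t$. For $s\ne t$, provisionally divide the bipartite graph $J_{st}$ between parts $s$ and $t$, so that the two degrees at each vertex differ by at most $1$.

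Let $e_t$ be $b_t$ minus the degree function of part $t$. Then $e_t$ is balanced and vanishes on $U_t$, and $\sum_te_t=0$. Whp $|e_t|=O(\eps'\w/T)$, where $\eps':=\eps/\lambda^2$. It suffices to find balanced integer functions $z_{st}=-z_{ts}$, vanishing on $U_s\cup U_t$, with
\begin{equation}\label{eq:z}
\sum_tz_{st}=e_s\qquad\text{and}\qquad|z_{st}|=O(\eps'\w/T^2).
\end{equation}
Indeed, Lemma~\ref{lem:degrees} with $x=1/2$ then redivides each $J_{st}$ so that the degrees of part $s$ grow by $z_{st}$.

Fix $v$, and let $T_v$ be the number of $t$ with $v\notin U_t$. On the complete graph formed by these indices, $(e_s(v)-e_t(v))/T_v$ is a flow with net outflow $e_s(v)$ at $s$. Round it to an integral flow $z_{st}(v)$ with the same outflows. This gives everything except balance.

The totals $Z_{st}:=\sum_v\chi(v)z_{st}(v)$ form a circulation $Z$ on $K_T$ with entries $O(\eps'\w(U)/T^2)$. Let $\triangle_{stu}$ be the unit circulation around $s,t,u$, taken to be zero if two indices coincide. For every $u$ we have $Z=\sum_{s<t}Z_{st}\triangle_{stu}$. Average this identity over $u$ and round the coefficients. The remainder is an integral circulation with entries $O(T)$, which we expand by the same identity with $u=1$. So $Z$ is an integer combination of triangles with coefficients $O(\eps'\w(U)/T^3)$.

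Divide the coefficient of each $\triangle_{stu}$ into integers $c(v)$, for $v\in U\sm(U_s\cup U_t\cup U_u)$, proportionally to $\w(v)$ up to rounding. These vertices have total weight at least $\w(U)/2$. Subtract $\chi(v)c(v)\triangle_{stu}$ from $z(v)$. Now all $z_{st}$ are balanced. Each pair of indices lies in at most $T$ triangles, so \eqref{eq:z} still holds.
\end{proof}

\section{Acyclic decompositions}\label{sec:funnels}

Here we construct a sparse digraph whose union with \emph{any} Eulerian expander on a given vertex set splits evenly into acyclic digraphs.

An \emph{$\eta$-funnel of width $r$} on disjoint sets $A,M,B$ is an acyclic orientation $F$ of a subgraph of $H$ with vertex set $A\cup M\cup B$, together with sets $A_0\In A\cap X$ of \emph{sources} and $B_0\In B\cap X$ of \emph{sinks}, such that $|A_0|=|B_0|$ and the following hold.
\begin{itemize}
\item[(F1)] Each edge lies inside $A$, lies inside $B$, or goes from $A$ to $M$, from $M$ to $B$, or from $A$ to $B$.
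\item[(F2)] Sources have $(d^-,d^+)=(0,r)$ and sinks have $(d^-,d^+)=(r,0)$. All other vertices have $d^+=d^-$, and $\eta^2\w\le d^+\le\eta\w$ on $M$.
\item[(F3)] The graphs underlying $F[A\cap X,B\cap Y]$ and $F[A\cap Y,B\cap X]$ are $\eta$-expanders.
\end{itemize}
Sources and sinks are called \emph{ports}. As $F$ is acyclic, ports exist.

\begin{lemma}\label{lem:funnel}
Let $\eta\ll\alpha\ll\beta\ll\lambda$. Let $J\In H$ be a $\lambda$-expander on $U$, and let $Z\In U\cap X$ with $\w(Z)\ge\lambda\w(U)$. Let $h\colon U\to\mathbb N$ satisfy $\lambda\alpha\w\le h\le\alpha\w/\lambda$, and $h=r$ on $Z$. Then there is a random pair of disjoint sets $A,B\In U$, with $\mathbb P(v\in A\cup B)\le3\beta$ for all $v\notin Z$, which always satisfies the following.
\begin{itemize}
\item[(i)] $A\cup B$ is $3\beta$-sparse and $|A\cap Z|=|B\cap Z|$.
\item[(ii)] Let $M\In U\sm(A\cup B)$ with $\w(M\cap X),\w(M\cap Y)\ge\lambda\w(U)/4$. After the deletion of any $\eta$-sparse edge set, $J$ contains an $\eta$-funnel of width $r$ on $A,M,B$ with sources $A\cap Z$ and sinks $B\cap Z$, in which every other $v\in A\cup B$ has $d^+(v)=h(v)$.
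\end{itemize}
\end{lemma}

\begin{proof}
Every $S\In U\sm Z$ satisfies $e_J(S,U\sm S)\ge\lambda^2\w(S)$. So there is a flow $f$ from $Z$, with at most $\lambda^{-2}$ on each edge, which has net inflow $d_J(v)$ at each $v\in U\sm Z$. Choose $f$ with least total value on the edges, and orient its support along the flow. This digraph is acyclic and has no edge entering $Z$. Let $g(v)$ be $d_J(v)$ plus the flow leaving $v$. For $v\notin Z$, this is the flow entering $v$. Put
\[
\kappa:=\alpha\beta\lambda^3/2,\qquad q(v):=\kappa g(v)/h(v)\in[\beta\lambda^5/2,\beta].
\]
Independently put each $v\in U$ into $A$ with probability $q(v)$, into $B$ with probability $q(v)$, and otherwise into neither.

We define a weighted digraph on $A\cup B$. An edge $uv$ in the support of $f$ which lies inside $A$ or inside $B$ gets weight $\kappa f(uv)/(q(u)q(v))$. It is directed along $f$ in $A$, and against $f$ in $B$. An edge $uv$ of $J$ between $A$ and $B$ is directed towards $B$ and gets weight $\kappa/(q(u)q(v))\ge\kappa$. All weights are at most $1/4$. Given $v\in A$, the expected weight leaving $v$ is $\kappa g(v)/q(v)=h(v)$. So is the expected weight entering $v$, unless $v\in Z$, when no edge enters $v$. The situation in $B$ is symmetric. Whp the following hold.
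\begin{itemize}
\item[(a)] All these weighted degrees are within $\nu\w(v)$ of their means.
\item[(b)] $A\cup B$ is $3\beta$-sparse, and each $v\in U$ sends at least $\beta\lambda^6\w(v)/4$ edges of $J$ to each of $A$ and $B$.
\item[(c)] $J[A\cap X,B\cap Y]$ and $J[A\cap Y,B\cap X]$ are $\beta^{O(1)}$-expanders (by Lemma~\ref{lem:sample}(ii)).
\end{itemize}
The characteristic function of $|A\cap Z|-|B\cap Z|$ is nonnegative, so its most likely value is $0$. This value has probability at least $1/(2n+1)$. Condition on it, which does not affect the vertices outside $Z$, and then condition on (a)--(c). It remains to check (ii).

Let $N:=|A\cap Z|$. The weight leaving $X$ equals the weight entering $Y$. So by (a), the right side of
\begin{equation}\label{eq:t}
t(M\cap X)-t(M\cap Y)=h((A\cup B)\cap Y)-h((A\cup B)\cap X)+rN
\end{equation}
is at most $\nu\w(U)$ in absolute value. Hence \eqref{eq:t} has an integer solution $t$ on $M$ with $\eta^2\w\le t\le\eta\w$. We aim for $d^+=d^-=t$ on $M$. By \eqref{eq:t}, the desired outdegrees in $X$ and indegrees in $Y$ have the same sum, and likewise with $X$ and $Y$ exchanged.

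Make the following choices independently, among the undeleted edges. Each $v\in M$ chooses $t(v)$ edges from $A$ and $t(v)$ edges to $B$ uniformly at random. By (b), a given edge is chosen with probability at most $\sqrt\eta$. Each $v\in A\sm Z$ chooses exactly $h(v)$ of its inedges, with probabilities proportional to their weights. By (a), these probabilities are $1\pm\sqrt\eta$ times the weights. Each $v\in B\sm Z$ chooses its outedges in the same way.

Only outedges at $A$ and inedges at $B$ are now missing. Whp the number missing at each $v$ is within $O(\sqrt\eta\,\w(v))$ of the weight of the $A$--$B$ edges at $v$. These numbers are balanced on each of the two graphs in (c). So Lemma~\ref{lem:degrees} supplies the missing edges, and they form two $\alpha^{O(1)}$-expanders.
\end{proof}

\begin{lemma}\label{lem:acyclic}
Let $F$ be an $\eta$-funnel of width $r$ on $A,M,B$, and let $E\In G$ be an Eulerian $\xi$-expander on $M$. Then $E$ can be oriented so that $F\cup E$ decomposes into $r$ acyclic digraphs with the following property. In each of them, every port has degree $1$, and every other vertex $v$ has $d^+(v)=d^-(v)\in\{\lfloor g(v)/r\rfloor,\lceil g(v)/r\rceil\}$, where $g:=d_{F\cup E}/2$.
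\end{lemma}

We first split $E$ almost evenly into a few acyclic digraphs. For this we use random labels modulo a prime, as in Alon's work on linear arboricity (see \cite[Chapter~5]{AS}). The funnel then corrects the degrees. It cannot correct an imbalance between $X$ and $Y$, so the edges inside $X$ and inside $Y$ have to be shared out in exactly the right numbers.

\begin{proof}
Choose a prime $p$ and $\kappa,\sigma$ with $\kappa\ll\sigma\ll1/p\ll\xi,\eta$. Let $T:=p-1$ and $N:=|A_0|$. Let $I^X$ and $I^Y$ be the sets of edges of $E$ inside $X$ and inside $Y$. Note that $r\ge\eta\delta$ by (F3). In sums of $g$ and $g_s$ we omit the ports.

\smallskip\noindent\textbf{Step 1:} \emph{Targets.}
Counting degrees gives $g(X)+|I^Y|+Nr=g(Y)+|I^X|$. Form a row of tokens, with a block of $g(v)$ tokens for each non-port $v\in X$ and a block of $|I^Y|$ tokens. Form a second row from $Y$ and $I^X$ in the same way. Deal each row cyclically to $1,\dots,r$, starting at $1$. Each number receives exactly $N$ more tokens from the second row than from the first.

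Group $1,\dots,r$ by their residues modulo $T$, and index the groups by $s\in\mathbb F_p^*$. Let group $s$ have size $r_s$, and let $g_s(v),i^X_s,i^Y_s$ be its shares of the blocks. Then
\begin{equation}\label{eq:deal}
g_s(X)+Nr_s-i^X_s=g_s(Y)-i^Y_s .
\end{equation}
Its share of a block of length $b$ is $b/T\pm(\nu b+3)$, and lies between $r_s\lfloor b/r\rfloor$ and $r_s\lceil b/r\rceil$.

We will decompose $F\cup E$ into acyclic digraphs $G_s$, in which the ports have degree $r_s$ and all other vertices have $d^+=d^-=g_s$. The lemma then follows by identifying each source with a different sink and splitting $G_s$ into $r_s$ parts by Proposition~\ref{prop:konig}.

\smallskip\noindent\textbf{Step 2:} \emph{Orienting $E$.}
Let $S\In M$ consist of a random set, containing each vertex independently with probability $\sigma$, and of all $v$ with $d_I(v)>\kappa|I|$ for some $I\in\{I^X,I^Y\}$. There are at most $4/\kappa$ vertices of the second kind, so whp $S$ is $2\sigma$-sparse. For each $I\in\{I^X,I^Y\}$, the probability that $S$ spans at least $\sigma^2|I|/2$ edges of $I$ is at least $\sigma^2/2$, and these two events are independent. Fix $S$ with all three properties.

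Orient $E[S]$ acyclically. Cancel the resulting differences $d^+-d^-$ by an integral flow in $E\sm E[S]$, using Proposition~\ref{prop:basic}, and orient its edges accordingly. The remaining edges form an Eulerian graph. Orient them along cycles, so that $d_E^+=d_E^-$.

\smallskip\noindent\textbf{Step 3:} \emph{Splitting $E$.}
Give each $v\in M\sm S$ independent uniform labels $\phi(v)\in\mathbb F_p$ and $\psi(v)\in(-1,1)$. On $S$ put $\phi=\psi=0$. The \emph{$s$-level} of $v$ is the integer $j$ with $|j|\le T/2$ and $\phi(v)=js$. We call $v$ \emph{$s$-extreme} if $|j|=T/2$. Let $\prec_s$ order $M$ by $s$-level. Ties are broken by $\psi$ if $s\in\{1,\dots,T/2\}$ and by $-\psi$ otherwise, and inside $S$ by a fixed topological order of $E[S]$. So the edges inside $S$ point forwards in every order. Any other edge points forwards in exactly one of $\prec_s$ and $\prec_{-s}$.

Consider an edge from $u$ to $v$ which is not inside $S$. If $\phi(v)\ne\pm\phi(u)$, put it into $E_s$ for $s=\phi(v)-\phi(u)$; it then goes up by one $s$-level. Otherwise choose $s$ uniformly at random, and put the edge into whichever of $E_s,E_{-s}$ has it pointing forwards.

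Each such edge lands in a given $E_s$ with probability exactly $1/T$. For $\phi(u)=\phi(v)$ this follows from the symmetry of $\psi$. For $\phi(u)\ne\phi(v)$ it follows by multiplying all labels $\phi$ by an element of $\mathbb F_p^*$.

Let $I\in\{I^X,I^Y\}$. If $|I|<1/\kappa$, then $I\In E[S]$. Suppose that $|I|\ge1/\kappa$. The variance of $|I\cap E_s|$ is at most $\sum_{v\notin S}d_I(v)^2\le2\kappa|I|^2$. So with probability at least $0.9$, for all $s$ we have
\[
|I\cap E_s|\le(1-\sigma^2/2)|I|/T+\kappa^{1/4}|I|\le|I|/T-\nu|I|-3 .
\]
In either case we can add the edges of $E[S]$ to the $E_s$ in such a way that $E_s$ has exactly $i^X_s$ edges of $I^X$ and $i^Y_s$ edges of $I^Y$. All edges of $E_s$ point forwards in $\prec_s$.

Whp the in- and outedges of each vertex $v$ are spread evenly over the labels $\phi$ of their other ends, up to $O(\sigma\w(v))$. We may therefore fix an outcome in which also the following hold.
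\begin{itemize}
\item[(a)] $d^\pm_{E_s}(v)\le d_E(v)/(2T)+O(\w(v)/p^2)$ for all $v\in M$ and all $s$. The corresponding lower bound holds unless $v$ is $s$-extreme.
\item[(b)] For each $s$, the set of $s$-extreme vertices is $3/p$-sparse.
\end{itemize}

\smallskip\noindent\textbf{Step 4:} \emph{Splitting $F$.}
Start with $G_s:=E_s$. A vertex $v\in M$ still needs $g_s(v)-d^-_{E_s}(v)$ inedges in $G_s$. These numbers sum to $d_F^-(v)\ge\eta^2\w(v)$. By (a), they are nonnegative and $O(\w(v)/p)$, and they equal $d_F^-(v)/T\pm O(\w(v)/p^2)$ unless $v$ is $s$-extreme. Partition the edges of $F$ entering $v$ uniformly at random into sets of these sizes, and add the sets to the $G_s$. Treat the edges leaving $v$ in the same way. Similarly, partition the inedges of each $v\in A\sm A_0$, and the outedges of each $v\in B\sm B_0$, into sets of sizes $g_s(v)$. All these partitions are independent.

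Each of these edges goes to $G_s$ with probability $1/T\pm O(1/(\eta p)^2)$, except that edges at $s$-extreme vertices do so with probability $O(1/(\eta^2p))$. Let $J$ be one of the two expanders in (F3). By (b), whp each $v\in V(J)$ still needs
\[
b_s(v)=d_J(v)/T\pm O\big(\w(v)/(\eta p)^2\big)
\]
edges in $G_s$. These are outedges if $v\in A$ and inedges if $v\in B$, and no other edges are missing. Clearly $\sum_sb_s=d_J$.

By \eqref{eq:deal}, once the edges of $I^X\cup I^Y$ are accounted for, $X$ needs as many outedges in $G_s$ as $Y$ needs inedges, and vice versa. Adding edges of $H$ preserves this. So $b_s$ is balanced on $V(J)$, and Lemma~\ref{lem:split}, with all $U_t$ empty and $\eps=O(1/(\eta^2p))$, distributes the edges of $J$ as required. Each $G_s$ is acyclic by (F1), since $F$ and $E_s$ are acyclic.
\end{proof}

\section{Routers}\label{sec:routers}

To join paths in a prescribed order we embed sorting networks, following \cite{HMMP,M}. A comparator is built around an even cycle and uses one of its two perfect matchings. In a decomposition the other matching must be used as well. We hand it to a second network, whose routing does not depend on which matching it receives. Exchanges between two factors also underlie the cycle absorber of \cite{KO}, and connecting paths are chosen as random walks in \cite{BJ}.

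\begin{lemma}\label{lem:router}
Let $\alpha\ll\beta\ll\lambda$. Let $J\In H$ be a $\lambda$-expander on $R$, where $\w\le D$ on $R$. Let $Z\In R\cap X$ satisfy $\w=D$ on $Z$ and $\w(Z)\ge\lambda\w(R)$. Let $A_0,B_0\In Z$ be disjoint sets of size $N\ge1$ whose union is $6\beta$-sparse, and let $\alpha D/2\le r\le12\alpha D$. Then there are an $O(\alpha)$-sparse graph $\Gamma\In J$ and $\sqrt\beta$-sparse sets $W_1,\dots,W_r\In R$ with the following property. For any bijections $\pi_1,\dots,\pi_r\colon B_0\to A_0$, the graph $\Gamma$ decomposes into $\Gamma_1,\dots,\Gamma_r$, where $\Gamma_c$ has vertex set $W_c$ and consists of $N$ disjoint paths, joining each $b\in B_0$ to $\pi_c(b)$.
\end{lemma}

\begin{proof}
Let $P$ be the transition matrix of the simple random walk on $J$. By Cheeger's inequality and the spectral bound on mixing (see \cite{LP}), there is an even $\ell=\lambda^{-O(1)}$ such that
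\begin{equation}\label{eq:mix}
P^j(u,v)=(1\pm1/3)\,d_J(v)/e(J)
\end{equation}
whenever $j\ge\ell/3$ has the parity of the distance between $u$ and $v$. A \emph{wire} is a path of length $\ell$ in $J$.

\smallskip\noindent\textbf{Step 1:} \emph{The design.}
There is a sorting network on $N$ inputs with $g=O(N\log^2n)$ comparators \cite{Ba}. By setting each comparator straight or crossed, one can realise any bijection from inputs to outputs. For each $c\in\mathbb Z_r$ take a copy with inputs $B_0$ and outputs $A_0$.

Assign to every comparator two input terminals $s,t$ and two output terminals $u,u'$ in $Z\sm(A_0\cup B_0)$, so that the terminals of any two consecutive networks are all distinct. For this, $12g$ vertices suffice. We have $N\le6\beta|Z|/\lambda^2$ by Proposition~\ref{prop:basic}(ii), so we can take them from a random subset of $Z$ of density $\beta^{3/4}$. The set $\Omega$ consisting of $A_0$, $B_0$ and all terminals is then $2\beta^{3/4}$-sparse. We need the following wires, each with one or two \emph{owners} in $\mathbb Z_r$.
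\begin{itemize}
\item[(W1)] Each link of network $c$ becomes a wire owned by $c$, with one exception. One link $ab$ is replaced by wires $as_1,t_1s_2,\dots,t_gb$ owned by $c$, where the $s_i,t_i$ are the input terminals of the comparators of network $c-1$.
\item[(W2)] Each comparator of network $c$ has wires $su,ut,su',u't$ owned by both $c$ and $c+1$. They form two $s$--$t$ paths $x_0\dots x_{2\ell}$ and $y_0\dots y_{2\ell}$, with $x_\ell=u$ and $y_\ell=u'$. It also has a wire $x_\ell y_\ell$ owned by $c+1$.
\item[(W3)] For each such comparator and each $0<i<2\ell$ with $i\ne\ell$, there are two wires $x_iy_i$, one owned by $c$ and one by $c+1$.
\end{itemize}
All wires are to be edge-disjoint, with interiors avoiding $\Omega$. Wires with a common owner are to have disjoint interiors. Let $\Gamma$ be the union of all wires, and let $W_c$ be the set of vertices on wires owned by $c$.

The two $s$--$t$ paths of a comparator form an even cycle, with perfect matchings $M_0\ni x_0x_1$ and $M_1$. Together with the wires $x_iy_i$ owned by $c+1$, the matching $M_0$ forms the path
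\[
s,\,x_1,\,y_1,\,y_2,\,x_2,\,x_3,\,\dots,\,y_{2\ell-1},\,t,
\]
and $M_1$ forms its mirror image. So either matching gives $c+1$ an $s$--$t$ path on the same vertex set. Since $c$ owns no wire $x_\ell y_\ell$, it obtains an $s$--$u'$ path and a $t$--$u$ path from $M_0$, but an $s$--$u$ path and a $t$--$u'$ path from $M_1$. Give $c$ the matching required by $\pi_c$, give the other one to $c+1$, and give every remaining wire to its owner. This is the desired decomposition.

\smallskip\noindent\textbf{Step 2:} \emph{The embedding.}
We choose the wires one at a time, those in (W1) and (W2) in a first round and those in (W3) in a second. The ends $a\ne b$ of a wire always lie on the same side of $H$. Consider a random walk of length $\ell$ from $a$, conditioned to end at $b$. We choose the wire by conditioning further on this walk being a path which respects the above disjointness requirements. We then \emph{record} the pair $(v,c)$ for each interior vertex $v$ and each owner $c$.

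Let $m_u(v)$ be the number of edges of $G$ between $u$ and $v$. The \emph{test functions of order $j$} are
\[
(v,c)\mapsto\mathbf 1_{c=c_0}\frac{(P^jm_u)(v)}{\w(u)}\quad(u\in V,\ c_0\in\mathbb Z_r),
\qquad
(v,c)\mapsto\frac{P^j(v,u)}{\alpha\w(u)}\quad(u\in R).
\]
Their values are at most $\nu^4/\alpha$, and there are polynomially many of each order. We claim that whp every test function of order $0$ has sum at most $\sqrt\beta/2$ over the recorded pairs. While this holds, each $W_c$ is $\sqrt\beta$-sparse. Also the used edges are $O(\alpha)$-sparse, since each owner has at most three edges at any vertex and $r=O(\alpha\w)$ on $\Omega$. So the claim implies the lemma.

Remove from the conditioned walk any fixed stretch of at least $\ell/3$ steps. By \eqref{eq:mix}, each outcome of the rest is at most twice as likely as for two independent unconditioned walks from $a$ and from $b$. Hence, while the claimed bounds hold, the walk meets a forbidden vertex or edge with probability $O(\ell\sqrt\beta/\lambda)$. It repeats a vertex with probability $O(\ell^2\mu/(\lambda\delta))$, as any two positions leave such a stretch free. So the further conditioning is on an event of probability at least $1/2$. Consequently, if $f_j$ is a test function of order $j$ and $c$ owns the wire, then given the past, the expected sum of $f_j(v,c)$ over its interior is at most
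\begin{equation}\label{eq:step}
4\sum_{i=1}^{\ell/2}\big(f_{j+i}(a,c)+f_{j+i}(b,c)\big),
\end{equation}
where $f_{j+i}$ is the corresponding function of order $j+i$.

For $j\ge1$, reversibility and the sparseness of $\Omega$ give
\[
\sum_{a\in\Omega}P^j(a,v)\le\frac{\w(v)}{\lambda D}\sum_{a\in\Omega}P^j(v,a)\le\frac{2\beta^{3/4}\w(v)}{\lambda^2D}.
\]
Since $\w\le D$ on $R$ and $r\le12\alpha D$, every test function of positive order has sum at most $\beta^{2/3}$ over $\Omega\times\mathbb Z_r$. Each pair in this set is an end and an owner of at most three wires. So by \eqref{eq:step} and Lemma~\ref{lem:conc}(i), whp every test function of order at most $\ell$ has sum $O(\ell\beta^{2/3})$ over the pairs recorded in the first round. Each wire of the second round has such pairs at both its ends, and no pair serves twice. The same argument shows that whp the second round adds $O(\ell^2\beta^{2/3})$ to each sum of order $0$. This proves the claim.
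\end{proof}

\section{Cycle decompositions}\label{sec:cycles}

Put $\lambda:=L^{-2}$ and take $V_0$ from Lemma~\ref{lem:core}. Let $D$ be the largest value of $\w$ on $V_0$, and let
\[
K:=2k/D\in\mathbb N,\qquad Z:=\{v\in V_0\cap X:\w(v)=D\}.
\]
By exchanging $X$ and $Y$ if necessary, we may assume that $\w(Z)\ge\lambda\w(V)$. Both $H$ and $H[V_0]$ are $2\lambda$-expanders. If $V_0$ contains light vertices, then their total weight is at least $\lambda\w(V)$.

\subsection{Absorbers}

We combine a funnel with a router inside $V_0$. If $K>1$, each of the $r$ networks closes up several cycles at once, which is how vertices of small degree can serve all $k$ cycles. If $K=1$, the router occupies heavy vertices, and we have to lead each cycle through those which its own network misses.

\begin{lemma}\label{lem:absorber}
Let $\alpha\ll\rho\ll\lambda$, and let $H'$ arise from $H$ by deleting a $\sqrt\rho$-sparse edge set. Let $k'=rK'$ for integers $r\in[\alpha D/2,12\alpha D]$ and $K'\in[K,12K]$, where $K'=1$ if $K=1$. Then there are a random set $U\In V$ and a random Eulerian graph $Q\In H'$, with $\mathbb P(v\in U)\le3\rho$ for all $v$, which always satisfy the following.
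\begin{itemize}
\item[(A1)] $U$ is $3\rho$-sparse.
\item[(A2)] $d_Q\le\alpha^2\w$ outside $U$, $d_Q=O(\alpha\w)$ on $U$, and $d_Q(v)=2k'$ for all heavy $v\in U$.
\item[(A3)] Let $E\In G\sm Q$ be an Eulerian $\xi$-expander on $V\sm U$ with $d_{Q\cup E}\le2k'$ on $V\sm U$. Then $Q\cup E$ decomposes into at most $k'$ cycles.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\eta\ll\alpha\ll\eta'\ll\alpha'\ll\beta\ll\rho$. We use Proposition~\ref{prop:basic}(i) and (ii) freely.

\smallskip\noindent\textbf{Step 1:} \emph{The funnel.}
Put each $v\in V_0$ into a set $R'$ independently with probability $q(v):=\rho\,d_{H'[V_0]}(v)/\w(v)\in[\lambda\rho,\rho]$. Give each edge $uv$ of $H'[R']$ the weight $y(uv):=\rho/(q(u)q(v))$. For some $\lambda_1=\rho^{O(1)}$ the following hold whp, and we condition on them.
\begin{itemize}
\item[(a)] $R'$ is $2\rho$-sparse, $H'[R']$ is a $2\lambda_1$-expander, and $d_y=(1\pm\nu)\w$ on $R'$.
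\item[(b)] $Z\cap R'$ has weight at least $2\lambda_1\w(V)$. So has the set of light vertices in $R'$, unless all of $V_0$ is heavy.
\end{itemize}
Apply Lemma~\ref{lem:funnel} to $H'$ and $Z\cap R'$, with $\lambda_1$ in place of $\lambda$, with $h:=r$ on $Z\cap R'$ and $h:=\lfloor k'\w/(2k)\rfloor$ elsewhere. We obtain $A$ and $B$. Let $A_0,B_0$ be their intersections with $Z\cap R'$, let $N:=|A_0|$, and let $R:=R'\sm(A\cup B)$.

If all of $V_0$ is heavy, we delete a further $\sqrt\beta$-sparse set from $R$ to achieve
\begin{equation}\label{eq:R}
\chi(R)=-N .
\end{equation}
This is possible. Indeed, (a) gives $|\chi(R')|\le\nu|R'|$, and $N\le|R'\cap(A\cup B)|=O(\beta|R'|/\lambda_1)$. So at most $\beta^{2/3}|R'|$ vertices have to be removed from one side, and we take them from a random subset of density $\sqrt\beta/2$.

Let $U:=R\cup A\cup B$. This satisfies (A1) and the probability bound. Let $F\In H'$ be an $\eta$-funnel of width $r$ on $A,V\sm U,B$, as given by Lemma~\ref{lem:funnel}(ii).

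\smallskip\noindent\textbf{Step 2:} \emph{The router.}
If $K=1$, let $r':=\lfloor\alpha'D\rfloor$ and $h':=\lfloor r'\w/D\rfloor$. Apply Lemma~\ref{lem:funnel} to $H'[R]$, $Z\cap R$ and $h'$, with parameters $\eta',\alpha',\beta,\lambda_1$. We obtain $A',B'\In R$, whose intersections $A_0',B_0'$ with $Z$ have a common size $N'$. If $K>1$, let these four sets be empty.

Apply Lemma~\ref{lem:router} to the $\lambda_1$-expander induced by $H'\sm F$ on
\[
(R\sm(A'\cup B'))\cup A_0\cup B_0\cup A_0'\cup B_0',
\]
with $A_0\cup A_0'$ and $B_0\cup B_0'$ in place of $A_0$ and $B_0$. We obtain $\Gamma$ and $W_1,\dots,W_r$.

\smallskip\noindent\textbf{Step 3:} \emph{The heavy vertices missed by the router.}
If $K>1$, then $R$ has no heavy vertices, and we let $\Lambda_1,\dots,\Lambda_r$ be empty. Suppose that $K=1$, and put $V_c:=(R\sm W_c)\cup A_0'\cup B_0'$. For $c=1,\dots,r$ in turn, we find a system $\Lambda_c$ of $N'$ disjoint paths from $A_0'$ to $B_0'$, made of unused edges of $H'[V_c]$, which covers all heavy vertices of $V_c$. Throughout, the used edges will be $O(\alpha)$-sparse.

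Let $M_c:=V_c\sm(A'\cup B')$. Lemma~\ref{lem:funnel}(ii) gives an $\eta'$-funnel $F_c$ of width $r'$ on $A',M_c,B'$ made of unused edges. The unused edges of $H'[M_c]$ form a $\lambda_1$-expander. Give them the weights $x:=2r'y/D$, which lie between $\alpha'$ and $2\alpha'/(\lambda^2\rho)$. On $M_c$ let $b:=2h'-d_{F_c}$, which takes even values. Only $O(\sqrt\beta)$-sparse sets have been removed from $H'[R']$, so (a) gives
\[
|b-d_x|\le\beta^{1/3}\alpha'\w .
\]

Suppose that all of $V_0$ is heavy. The set $W_c$ is spanned by $N+N'$ paths of $H$ with ends in $X$, so their interior vertices have $\chi$-sum $-N-N'$. By \eqref{eq:R}, $\chi(V_c)=N'$. So the function which is $r'$ on $A_0'\cup B_0'$ and $2r'$ on the rest of $V_c$ is balanced. Subtracting $d_{F_c}$ shows that $b$ is balanced.

Otherwise, $\sum_v\chi(v)b(v)$ is even and at most $\beta^{1/3}\alpha'\w(V)$ in absolute value. By (b), we can make $b$ balanced by changing it at each light vertex $v$ by an even amount of at most $\beta^{1/4}\alpha'\w(v)$.

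In both cases Lemma~\ref{lem:degrees} gives an Eulerian $(\alpha')^{O(1)}$-expander $E_c$ on $M_c$ with degrees $b$. In $F_c\cup E_c$, heavy vertices other than ports have degree $2r'$, and light vertices have degree at most $3r'\w/D\le2r'$. So each of the $r'$ digraphs given by Lemma~\ref{lem:acyclic} is a suitable system of paths. Let $\Lambda_c$ be one of them, chosen uniformly at random. Only its edges count as used. It contains a given vertex $v$ with probability at most $2\w(v)/D$. As $r\le12\alpha D$, whp the used edges remain $O(\alpha)$-sparse, and we fix such an outcome.

\smallskip\noindent\textbf{Step 4:} \emph{Verification.}
Let $Q:=F\cup\Gamma\cup\bigcup_c\Lambda_c$. All vertices of $A_0\cup B_0\cup A_0'\cup B_0'$ have degree $2r$ in $Q$, and so do all heavy vertices of $R$. If any of these vertices is heavy, then $K=1$ and $r=k'$. The other heavy vertices of $A\cup B$ have degree $2h=2k'$. Outside $U$ we have $d_Q=d_F\le2\eta\w$. It follows that $Q$ is Eulerian and satisfies (A2).

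Let $E$ be as in (A3). Lemma~\ref{lem:acyclic} decomposes $F\cup E$ into acyclic digraphs $G_1,\dots,G_r$ with outdegrees at most $K'$, in which all ports have degree $1$. Apply Proposition~\ref{prop:konig} to $G_c$, with the sources temporarily identified with the sinks. As $G_c$ is acyclic, it splits into $K'$ families, each consisting of disjoint paths from $A_0$ to $B_0$. If $K=1$, add the paths of $\Lambda_c$ to the only family.

Order each family cyclically, and let $\pi_c$ map the end of each path to the start of the next. This is a bijection from $B_0\cup B_0'$ to $A_0\cup A_0'$. Decompose $\Gamma$ accordingly. The paths of $\Gamma_c$ meet those of the families only at their ends. So they turn each nonempty family into one cycle, and all edges are used.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cycles}}

We construct absorbers for all $k$ cycles and then share out the remaining edges among them. Choose $\alpha\ll\rho\ll\lambda$.

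\smallskip\noindent\textbf{Step 1:} \emph{The absorbers.}
We first write $k=k_1+\dots+k_T$, where each $k_i$ is a product as in Lemma~\ref{lem:absorber}. Let $r_0:=\lfloor\alpha D\rfloor$, and take terms $r_0K$ until the remainder $k_0$ lies in $[10r_0K,11r_0K)$. If $K=1$, then $k_0$ is the last term. Otherwise let $a:=\min\{r_0,K\}$ and $b:=\max\{r_0,K\}$. Choose $y\in[b,b+a)$ with $y\equiv k_0\pmod a$. Then $k_0=(a+1)y+ax$ with $6b\le x\le11b$, which gives two admissible terms. Note that $T=\Theta(1/\alpha)$ and $a_i:=k_i/k=\Theta(\alpha)$.

An \emph{item} is a vertex of $G$ or an edge of $G\sm H$. Each item $j$ has a \emph{mass} $m_j$ and a sign $\theta_j$:
\[
(m_j,\theta_j):=\begin{cases}
(k-d_G(v)/2,\,-\chi(v))&\text{if $j$ is a heavy vertex }v,\\
(d_G(v)/2,\,\chi(v))&\text{if $j$ is a light vertex }v,\\
(1,\,-\chi(v))&\text{if $j$ is an edge }uv.
\end{cases}
\]
So the mass of a heavy vertex counts the cycles which will miss it, and the mass of a light vertex counts those which will visit it. Let $\chi_0$ be the sum of $\chi$ over the heavy vertices. Since $d_H$ is balanced,
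\begin{equation}\label{eq:mass}
\sum_j\theta_jm_j=-k\chi_0 .
\end{equation}

For $i=1,\dots,T$, apply Lemma~\ref{lem:absorber} with $k'=k_i$ and $H'=H\sm(Q_1\cup\dots\cup Q_{i-1})$ to obtain $U_i$ and $Q_i$. Call the pair $(j,i)$ \emph{forced} if $j$ is a vertex of $U_i$ or an edge meeting $U_i$. By Markov's inequality, with probability at least $1/2$ the items forced for $i$ have at most a $12\rho$-fraction of the total mass. We condition each step on this. Given the past, a vertex then lies in $U_i$ with probability at most $6\rho$. So whp each vertex lies in at most $12\rho T$ of the $U_i$. By (A2), the union of the $Q_i$ then stays $O(\rho)$-sparse, and the process runs to the end. Fix such an outcome.

\smallskip\noindent\textbf{Step 2:} \emph{Sharing out the items.}
We claim that there are integers $y_{ji}\ge0$ with the following properties.
\begin{itemize}
\item[(Y1)] $\sum_iy_{ji}=m_j$ for each $j$, and $\sum_j\theta_jy_{ji}=-k_i\chi_0$ for each $i$.
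\item[(Y2)] If $(j,i)$ is forced, then $y_{ji}=d_{Q_i}(j)/2$ for a light vertex $j$, and $y_{ji}=0$ for any other item.
\item[(Y3)] If $(j,i)$ is not forced, then $y_{ji}=(1\pm O(\rho))a_im_j\pm1$.
\item[(Y4)] If $v\notin U_i$, then $\sum_{e\ni v}y_{ei}=a_id_{G\sm H}(v)\pm O(\rho\alpha\w(v))$.
\end{itemize}

We first find a real solution. By \eqref{eq:mass}, the values $a_im_j$ satisfy (Y1). To obtain (Y2), each forced entry $(j,i)$ of the signed matrix $(\theta_jy_{ji})$ has to be changed by some amount $z=O(a_im_j)$. Consider the pairs $(j',i')$ for which none of $(j,i')$, $(j',i)$, $(j',i')$ is forced. With respect to the weights $a_{i'}m_{j'}$, they form a $(1-O(\rho))$-fraction of all pairs. Divide $z$ among them in proportion to these weights. Add each share to the entries $(j,i)$ and $(j',i')$, and subtract it from $(j,i')$ and $(j',i)$. This preserves (Y1). The forced entries have an $O(\rho)$-fraction of the weight in every row and every column. So in total, each unforced entry $(j,i)$ changes by $O(\rho a_im_j)$. The resulting $y_{ji}$ are nonnegative and satisfy (Y3) without the term $\pm1$. They satisfy (Y4) by (A1).

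We now round by the method of Beck and Fiala \cite{BF}. Suppose that there are $f>4T$ nonintegral entries. We vary only these, keeping fixed the sums in (Y1) and those sums in (Y4) which have more than $8$ nonintegral terms. A row with a nonintegral entry has at least two, and each entry occurs in at most two sums in (Y4). So there are at most $f/2+T+f/4<f$ linear conditions, and we can move until another entry becomes an integer. When at most $4T$ nonintegral entries remain, we round them all at once. This can be done preserving (Y1), because the signed matrix has integral row and column sums. Altogether each entry is rounded up or down, and each sum in (Y4) changes by at most $8+4T$. This proves the claim.

\smallskip\noindent\textbf{Step 3:} \emph{Sharing out the rest of $H$.}
The sets $I_i:=\{e:y_{ei}=1\}$ partition the edges of $G\sm H$, and $I_i$ avoids $U_i$. Let $g_i(v):=k_i-y_{vi}$ for heavy $v$, and $g_i(v):=y_{vi}$ for light $v$. Then $\sum_ig_i=d_G/2$. Light vertices have mass at most $k/2$, so $g_i\le k_i$ outside $U_i$ by (Y3). Put
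\[
H^*:=H\sm\bigcup_iQ_i,\qquad b_i:=2g_i-d_{Q_i}-d_{I_i}.
\]
Then $\sum_ib_i=d_{H^*}$. Each $b_i$ is balanced by (Y1), and vanishes on $U_i$ by (Y2) and (A2). Outside $U_i$ we have $b_i=a_id_{H^*}\pm O(\rho\w/T)$, by (Y3), (Y4) and (A2).

As $H^*$ is a $\lambda$-expander, Lemma~\ref{lem:split} applies with $\eps=O(\rho)$. It decomposes $H^*$ into $\alpha^{O(1)}$-expanders $H_i$ on $V\sm U_i$ with degrees $b_i$. Let $E_i:=H_i\cup I_i$. The graph $Q_i\cup E_i$ has degrees $2g_i$, so $E_i$ is Eulerian. By (A3), $Q_i\cup E_i$ decomposes into at most $k_i$ cycles. Hence $G$ decomposes into at most $k$ cycles. A vertex of maximum degree shows that there are exactly $k$. \qed

\section{Path decompositions and linear arboricity}\label{sec:paths}

As in \cite{GKO}, we turn cycles into paths by means of an auxiliary vertex. Its degree may be far larger than all other degrees, which Theorem~\ref{thm:cycles} allows.

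\begin{proof}[Proof of Theorem~\ref{thm:paths}]
We take $C$ large compared with the constant of Theorem~\ref{thm:cycles}. For (i), delete the matching. What remains is Eulerian, with maximum degree $2\lfloor\Delta/2\rfloor$ and conductance at least $\gamma/2$. So Theorem~\ref{thm:cycles} applies.

For (ii) and (iii), let $k:=\lceil\Delta/2\rceil$ if $\Delta$ is odd or \eqref{eq:def} holds, and $k:=\Delta/2+1$ otherwise. Let $k^*:=\max\{k,odd(G)/2\}$. We have to show that $pn(G)\le k^*$ and $la(G)\le k$. We claim that there are integers $t(v)\ge0$ with
\[
t(v)\equiv d_G(v)\pmod2,\qquad t(v)\le\min\{2k-d_G(v),m+2\},\qquad\sum_vt(v)=2k^*.
\]
Start with $t=1$ on the vertices of odd degree and $t=0$ elsewhere. If $odd(G)\ge2k$, we are done. Otherwise $odd(G)\le2k-2\le\Delta<n$, and we raise values in steps of $2$. If $2k>\Delta$, then every vertex of even degree can take the value $2$, so the sum can reach $2n-odd(G)\ge n+1\ge2k$. If $2k=\Delta$, then $t(v)$ can reach at least $\min\{\Delta-d_G(v),m\}$, and we use \eqref{eq:def}. This proves the claim.

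Form $G_1$ by joining a new vertex $w$ to each $v$ by $t(v)$ edges. If $k^*=k$, let $G_2:=G_1$. Otherwise form $G_2$ from $G$ by joining $w$ to $2k$ vertices of odd degree and adding a matching which pairs up the others, possibly creating parallel edges. Both multigraphs are Eulerian, with minimum degree at least $\delta(G)$ and multiplicities at most $m+2$. Their maximum degrees are $2k^*$ and $2k$ respectively, attained at $w$.

Both have conductance at least $\gamma/3$. To see this, let $S\In V:=V(G)$, and let $e$ be the number of edges of $G_i$ leaving $S$. Degrees in $V$ have at most doubled. If $\vol_G(S)\le\vol_G(V\sm S)$, then $S$ has volume at most $2e/\gamma$ in $G_i$. Otherwise its complement in $G_i$ has volume at most $3\vol_G(V\sm S)+e_{G_i}(\{w\},S)\le3e/\gamma$.

By Theorem~\ref{thm:cycles}, $G_1$ decomposes into $k^*$ cycles and $G_2$ into $k$ cycles, all of which contain $w$. Deleting $w$ and the added matching leaves decompositions of $G$ into at most $k^*$ paths and into $k$ linear forests.
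\end{proof}

\end{document}
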